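\documentclass[reqno,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\C\mathrm{P}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ham}{\mathrm{Ham}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\fix}{Fix}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[A growth gap on monotone symplectic manifolds]
{A growth gap for Hamiltonian diffeomorphisms of monotone symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
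We prove a sharp growth gap for Hamiltonian diffeomorphisms of closed monotone symplectic manifolds with semisimple quantum homology: one finite bar in the Floer barcode forces the volume of the graph to grow at least linearly along prime iterates. This applies to every Hamiltonian diffeomorphism of $\CP^n$ with at least $n+2$ non-degenerate fixed points. Without semisimplicity, either the same bound holds or an arc in the Lagrangian Grassmannian bundle is stretched linearly.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the slowest possible growth of the iterates of a Hamiltonian diffeomorphism. Throughout, $(M^{2n},\omega)$ is a closed connected symplectic manifold which is monotone, and scaled so that $[\omega]=2c_1(TM)$ in $H^2(M;\R)$. We fix a compatible almost complex structure $J$ and use the associated metric. The size of $g\in\ham(M)$ can be measured by
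\[
\Gamma(g):=\max_{x\in M}\|\ud g(x)\|
\quad\text{and}\quad
V(g):=\vol_{2n}\{(x,g(x))\mid x\in M\}.
\]
The singular values of $\ud g(x)$ come in pairs $\lambda_i^{\pm1}$, so
\begin{equation}\label{eq:VGamma}
V(g)=\int_M\prod_{i=1}^n(\lambda_i+\lambda_i^{-1})
\leq 2^n\int_M\|\ud g\|^n
\leq 2^n\vol(M)\,\Gamma(g)^n .
\end{equation}

The problem of restricting the growth of sequences such as $\Gamma(\varphi^k)$ goes back to D'Ambra and Gromov \cite{DG91}. Polterovich found a growth gap on closed symplectic manifolds with $\pi_2=0$: for every Hamiltonian diffeomorphism $\varphi\neq\mathrm{id}$, the sequence $\Gamma(\varphi^k)$ grows at least at a rate depending only on the manifold \cite{Pol02}. Frauenfelder and Schlenk obtained linear lower bounds for volume growth in cotangent bundles \cite{FS05}. On $\CP^n$ such a statement must have exceptions, since unitary maps are isometries. Polterovich suggested that on the sphere a third fixed point should restore linear growth \cite[1.4.D]{Pol02}, and Franks and Handel proved the companion statement about word length by two-dimensional methods \cite{FH06}. To our knowledge, no growth gap was known on $\CP^n$ for $n\geq2$. Polterovich's argument uses the action difference of two fixed points, which is now defined only modulo the areas of spheres.

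We show that the gap persists, and that all exceptions have a Floer barcode without finite bars. Let $\beta(\varphi;\F)\geq0$ be the boundary depth of $\varphi$ over the field $\F$, that is, the length of its longest finite bar (see Section~\ref{se:barcodes}).

\begin{thm}\label{thm:main}
Assume that the even quantum homology of $M$ with ground field $\Q$ is semisimple. For every $\varphi\in\ham(M)$ with $\beta(\varphi;\Q)>0$, there exists $c>0$ such that
\[
V(\varphi^p)\geq cp
\quad\text{and}\quad
\Gamma(\varphi^p)\geq cp^{1/n}
\quad\text{for every prime } p.
\]
\end{thm}

The hypothesis on $M$ holds for projective spaces, complex Grassmannians and their monotone products. The fixed points of $\varphi$ need not be non-degenerate or isolated.

\begin{cor}\label{cor:gap}
Let $M$ be as in Theorem~\ref{thm:main} and let $\varphi\in\ham(M)$. Either $\beta(\varphi^m;\Q)=0$ for all $m\geq1$, or there exists $c>0$ such that
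\[
\max_{1\leq j\leq k}V(\varphi^j)\geq ck
\quad\text{and}\quad
\max_{1\leq j\leq k}\Gamma(\varphi^j)\geq ck^{1/n}
\quad\text{for all } k\geq1 .
\]
The second case holds as soon as some iterate has more than $\dim H_*(M;\Q)$ non-degenerate contractible fixed points.
\end{cor}

The linear rate for $V$ is optimal on every $M$ (Section~\ref{se:sharp}). Rotations with $n+1$ fixed points show that the threshold $n+2$ is optimal on $\CP^n$. We do not obtain a linear bound for $\Gamma$ when $n\geq2$, nor a bound for each individual composite iterate.

For a general monotone manifold, let $\pi:E\to M$ be the bundle of Lagrangian subspaces of $TM$, with any Riemannian metric. The differential of $\varphi$ induces a diffeomorphism $\Phi$ of $E$.

\begin{thm}\label{thm:general}
Let $M$ be any closed monotone symplectic manifold and let $\varphi\in\ham(M)$ satisfy $\beta(\varphi;\Q)>0$. There exists $c>0$ such that at least one of the following holds:
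\begin{enumerate}[(i)]
\item $V(\varphi^p)\geq cp$ for every prime $p$;
\item some smooth arc $\gamma$ in $E$ satisfies $\mathrm{length}(\Phi^k\circ\gamma)\geq ck$ for all $k\geq1$.
\end{enumerate}
\end{thm}

Both theorems come from a statement about barcodes. Let $b_\varepsilon(\varphi;\F)$ be the number of finite bars of length at least $\varepsilon$.

\begin{thm}\label{thm:bars}
Let $M$ be any closed monotone symplectic manifold and let $\varphi\in\ham(M)$ satisfy $\beta(\varphi;\Q)>0$. There exists $\varepsilon>0$ such that, for every large enough prime $p$,
\[
b_\varepsilon(\varphi^p;\F_p)\,\beta(\varphi^p;\F_p)\geq \frac p8\,\beta(\varphi;\Q).
\]
\end{thm}

The closest earlier result is due to Shelukhin \cite{She22}. In his work on the Hofer--Zehnder conjecture, he proved that passing from $\varphi$ to $\varphi^p$ multiplies the total length of the finite bars over $\F_p$ by at least $p$, and that semisimplicity bounds $\beta$. This produces linearly many bars, but they could all be very short, and short bars say nothing about volume. On the other hand, Çineli, Ginzburg and Gürel bounded $b_\varepsilon$ by volume for each fixed $\varepsilon$, in their study of exponential growth \cite{CGGa,CGGb}. The new point in Theorem~\ref{thm:bars} is that $\varepsilon$ does not depend on $p$.

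We prove it with the $\Z/p\Z$-equivariant Floer complex of Seidel, Shelukhin--Zhao and Shelukhin \cite{Sei15,SZh21,She22}. We give the equivariant parameter a small positive valuation, an operation reminiscent of the d\'ecalage of Berthelot and Ogus \cite{BO78}. The short bars then split off from the complex. Because of the grading, this change of valuation costs only a small fraction of the torsion that Smith theory provides.

\subsection*{Organization of the paper}
Section~\ref{se:prelim} collects what we need about matrices over valued fields, barcodes and the augmented action. Section~\ref{se:long} compares long bars with fixed points and with volume. Section~\ref{se:smith} establishes a Smith inequality involving only the long bars of the iterate. Section~\ref{se:proof} contains the proofs of the statements above and the example showing sharpness.

\section{Preliminaries}\label{se:prelim}

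\subsection{Exponents of a matrix}

The Novikov field $\Lambda$ over $\F$ consists of the series $\sum_j c_jT^{t_j}$ with $c_j\in\F$, $t_j\in\R$ and $t_j\to+\infty$. Its valuation $\nu$ is the least exponent that occurs, and $\Lambda_0:=\{\nu\geq0\}$.

Let $P$ be a matrix of rank $r$ over a field with a real valuation extending $(\Lambda,\nu)$. Invertible row and column operations over the valuation ring bring $P$ to the form $\diag(T^{e_1},\ldots,T^{e_r},0,\ldots,0)$, where $e_1\leq\cdots\leq e_r$. We call the numbers $e_i=e_i(P)$ the \emph{exponents} of $P$. The sum $e_1+\cdots+e_j$ is the least valuation of a $j\times j$ minor. In particular, the exponents do not change under extension of the valued field.

\begin{lem}\label{lem:conj}
Let $P$ be a square matrix and $Q=\diag(T^{t_x})$, where the $t_x$ lie in an interval of length $\eta$. Then $|e_i(Q^{-1}PQ)-e_i(P)|\leq\eta$ for all $i$.
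\end{lem}

\begin{proof}
For a matrix or a vector, write $\nu$ for the least valuation of an entry. We claim that $e_i(P)$ is the maximum of $\nu(P-P')$ over the matrices $P'$ of rank less than $i$. We may assume that $P$ is in normal form. Keeping its first $i-1$ diagonal entries gives a $P'$ with $\nu(P-P')=e_i$. Conversely, any $P'$ of rank less than $i$ kills a vector $w$ of valuation $0$ in the span of the first $i$ basis vectors, and then $\nu(P-P')\leq\nu(Pw)\leq e_i$. The lemma follows from the claim, since conjugation by $Q$ preserves ranks and changes the valuation of each entry by at most $\eta$.
\end{proof}

\subsection{Floer barcodes}\label{se:barcodes}

We follow the conventions of \cite{She22}. Hamiltonians are smooth and $1$-periodic in time, $\iota_{X_H}\omega=-\ud H$, and $\varphi_H$ is the time-one map. The Hamiltonian $H^{(k)}_t:=kH_{kt}$ generates $\varphi_H^k$. A contractible $1$-periodic orbit $x$ with capping $w$ has action
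\[
\mathcal A_H(x,w)=\int_0^1H_t(x(t))\,\ud t-\int_w\omega .
\]
The Conley--Zehnder index $\mu$ equals $n$ at a maximum of a small Morse function. Adding a sphere $A$ to the capping lowers both $\mathcal A_H$ and $\mu$ by $2c_1(A)$. For non-degenerate $H$, the number
\[
a(x):=\mathcal A_H(x,w)-\mu(x,w)
\]
therefore depends only on $x$. It is a variant of the augmented action of Ginzburg and Gürel \cite{GG09}. We set $\Delta(H):=\max a-\min a$.

The Floer complex is the free $\Lambda_0$-module on the contractible orbits, each trajectory being weighted by $T$ to the power of its energy. Since the differential lowers the index by one, it has the form
\begin{equation}\label{eq:d}
dx=\sum_y n_{yx}\,T^{a(x)-a(y)+1}\,y,
\end{equation}
where the $n_{yx}$ are integers independent of $\F$. The exponents of $d$ are the lengths of the finite bars of $\varphi_H$, counted modulo recapping \cite{PS16,UZ16,She22}. We list them in decreasing order and complete the list with zeros:
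\[
\beta_1(\varphi_H;\F)\geq\beta_2(\varphi_H;\F)\geq\cdots\geq0 .
\]
They depend only on $\varphi_H$. By the stability theorem \cite{UZ16},
\begin{equation}\label{eq:stab}
|\beta_i(\varphi;\F)-\beta_i(\psi;\F)|\leq 2\,d_{\mathrm{Hofer}}(\varphi,\psi)
\quad\text{for all } i .
\end{equation}
Hence the $\beta_i$ extend by continuity to $\ham(M)$. We put $\beta:=\beta_1$ and $b_\varepsilon:=\#\{i\mid\beta_i\geq\varepsilon\}$.

The matrix $(n_{yx})$ has all its exponents equal to zero. So \eqref{eq:d} and Lemma~\ref{lem:conj} give, for non-degenerate $H$,
\begin{equation}\label{eq:betaDelta}
\beta(\varphi_H;\F)\leq\Delta(H)+1 .
\end{equation}

\begin{lem}\label{lem:fields}
For every $\varphi\in\ham(M)$, $\beta(\varphi;\F_p)$ tends to $\beta(\varphi;\Q)$ as the prime $p$ tends to infinity.
\end{lem}

\begin{proof}
By \eqref{eq:stab}, it suffices to treat a non-degenerate $\varphi$. Every minor of \eqref{eq:d} is an integer times a power of $T$. When $p$ divides none of the non-zero integers that occur, the exponents over $\F_p$ and over $\Q$ agree.
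\end{proof}

Semisimplicity enters only through the following result.

\begin{thm}[Shelukhin {\cite[Section~2]{She22}}]\label{thm:depth}
If the even quantum homology of $M$ is semisimple with ground field $\Q$, then it is semisimple with ground field $\F_p$ for every large enough prime $p$. For these primes, $\beta(\psi;\F_p)\leq8n$ for all $\psi\in\ham(M)$.
\end{thm}

\subsection{The augmented action as a Birkhoff sum}

Sending a Lagrangian subspace with orthonormal basis $(v_i)$ to $(v_1\wedge\cdots\wedge v_n)^{\otimes2}$ defines a map $\delta$ from $E$ to the unit circle bundle of $(\bigwedge^n_\C TM)^{\otimes2}$. The real Chern class of this line bundle is $[\omega]$. The circle bundle thus has a connection form $\alpha_0$, of integral $1$ on the fibers, whose differential is the pull-back of $-\omega$. The form $\alpha:=-\delta^*\alpha_0$ on $E$ satisfies $\ud\alpha=\pi^*\omega$.

The flow of $H$ lifts to an isotopy $(\Phi_t)$ of $E$, generated by a vector field $Y_t$, and $\Phi=\Phi_1$. In the spirit of Polterovich's action--Maslov homomorphism \cite{Pol97}, we define $S_k=S_k^H:E\to\R$ by
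\[
S_k(\ell):=\int_0^k\big(H_t\circ\pi-\alpha(Y_t)\big)(\Phi_t(\ell))\,\ud t .
\]
For fixed $k$, this function depends continuously on $H$ in the $C^2$-topology. We have $S_k^H=S_1^{H^{(k)}}$. Periodicity of $H$ and Cartan's formula give
\begin{equation}\label{eq:cocycle}
S_k=\sum_{i=0}^{k-1}S_1\circ\Phi^i
\quad\text{and}\quad
\ud S_k=\alpha-(\Phi^k)^*\alpha .
\end{equation}

\begin{lem}\label{lem:S}
There is a constant $C_0$, depending only on $n$, with the following properties.
\begin{enumerate}[(i)]
\item If $\pi(\ell)=\pi(\ell')$, then $|S_k(\ell)-S_k(\ell')|\leq C_0$.
\item If $x$ is a non-degenerate contractible orbit of $H^{(k)}$ and $\pi(\ell)=x(0)$, then $|a(x)-S_k(\ell)|\leq C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a unitary trivialization of $TM$ along the trajectory of $\pi(\ell)$. In case (ii), take one that extends over a capping $w$. The linearized flow becomes a path $(A_t)_{0\leq t\leq k}$ of symplectic matrices starting at the identity. Let $m(\ell)$ be the variation of $\frac1{2\pi}\arg\delta(A_t\ell)$ along this path. It is classical that $|m(\ell)-m(\ell')|$ is bounded in terms of $n$ alone, and that the same holds for $|m(\ell)+\mu(x,w)|$ with our sign convention for $\mu$; see \cite{BG92,SZ92}.

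Statement (i) follows, because $S_k(\ell)-S_k(\ell')=m(\ell)-m(\ell')$. In case (ii), Stokes' formula shows that the integral of $\alpha$ along $t\mapsto\Phi_t(\ell)$ is $\int_w\omega-m(\ell)$. Hence $S_k(\ell)=\mathcal A_{H^{(k)}}(x,w)+m(\ell)$.
\end{proof}

\begin{cor}\label{cor:Delta}
Given $H$, there exist $R>0$ and a $C^2$-neighborhood $\mathcal U$ of $H$ such that $\Delta(G^{(k)})\leq Rk$ whenever $G\in\mathcal U$, $k\geq1$ and $G^{(k)}$ is non-degenerate.
\end{cor}

\begin{proof}
By \eqref{eq:cocycle} and Lemma~\ref{lem:S}(ii), $\Delta(G^{(k)})\leq2k\max|S_1^G|+2C_0$.
\end{proof}

\section{Long bars, fixed points and volume}\label{se:long}

The two propositions of this section follow Çineli, Ginzburg and Gürel \cite{CGGa}. We include proofs of the forms that we use.

\subsection{Existence of a finite bar}

\begin{prop}\label{prop:bar}
If $\varphi\in\ham(M)$ has more than $\dim H_*(M;\F)$ non-degenerate contractible fixed points, then $\beta(\varphi;\F)>0$.
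\end{prop}

\begin{proof}
Write $\varphi=\varphi_H$ and let $x_1,\ldots,x_m$ be non-degenerate contractible orbits, with $m>\dim H_*(M;\F)$. Measure the distance between loops by $\int_0^1\mathrm{dist}(x(t),y(t))\,\ud t$. Choose $r>0$ such that no other $1$-periodic orbit lies within distance $5r$ of any $x_i$. By the Arzel\`a--Ascoli theorem, there is $\eta>0$ such that $\|\dot y-X_H(y)\|_{L^2}\geq2\eta$ for every smooth loop $y$ whose distance to some $x_i$ lies in $[r,2r]$.

Let $G$ be non-degenerate and sufficiently $C^2$-close to $H$. It has exactly one orbit $x_i'$ within distance $2r$ of $x_i$, and $x_i'$ is within distance $r$ of $x_i$. Moreover, $\|\dot y-X_G(y)\|_{L^2}\geq\eta$ for the loops $y$ above. Use a regular almost complex structure close to $J$. A Floer trajectory $v$ joining $x_i'$ to another orbit travels a distance at least $r$ among these loops. Its energy is $\int\|\partial_sv\|_{L^2}\|\partial_tv-X_G(v)\|_{L^2}\,\ud s$, computed in a metric close to the fixed one, so it is at least $\varepsilon:=\eta r/2$. The differential has no diagonal entries, because recapping preserves the parity of the index.

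Modulo $T^\varepsilon$, the $x_i'$ thus span a direct summand of the Floer complex with zero differential. The homology of the complex modulo $T^\varepsilon$ is the sum of $\dim H_*(M;\F)+2b_\varepsilon(\varphi_G;\F)$ copies of $\Lambda_0/T^\varepsilon$ and of finitely many modules $\Lambda_0/T^t$ with $t<\varepsilon$. Therefore $m\leq\dim H_*(M;\F)+2b_\varepsilon(\varphi_G;\F)$, and $\beta(\varphi_G;\F)\geq\varepsilon$. We conclude by letting $G$ tend to $H$.
\end{proof}

\subsection{A Crofton inequality}

\begin{prop}\label{prop:crofton}
For every $\varepsilon>0$ there is $C_\varepsilon>0$ such that $b_\varepsilon(g;\F)\leq C_\varepsilon V(g)$ for every $g\in\ham(M)$ and every field $\F$.
\end{prop}

\begin{proof}
Choose functions $f_1,\ldots,f_N$ whose differentials span $T_y^*M$ at every point $y$. For $v\in\R^N$, let $\psi_v$ be the time-one map of $\sum v_if_i$. Fix a closed ball $B\subset\R^N$ centered at $0$, so small that each $\psi_v$ with $v\in B$ has Hofer norm at most $\varepsilon/4$ and that
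\[
\Psi:(v,y)\mapsto(\psi_v(y),y)\in M\times M
\]
is a submersion on a neighborhood of $B\times M$.

The preimage $Z\subset B\times M$ of the graph of $g$ under $\Psi$ has dimension $N$. Its fiber over $v\in B$ is $\fix(g\psi_v)$. By Sard's theorem, $g\psi_v$ is non-degenerate for almost every $v$. By \eqref{eq:stab}, it then has at least $b_\varepsilon(g;\F)$ finite bars, hence at least that many fixed points. The area formula for the projection $Z\to B$ gives
\[
\vol_N(B)\,b_\varepsilon(g;\F)\leq\vol_N(Z).
\]
By compactness, the fibers of $\Psi$ in $B\times M$ have bounded volume, and the singular values of $\ud\Psi$ on $(\ker\ud\Psi)^\perp$ are bounded below. Since $TZ$ contains $\ker\ud\Psi$, the coarea formula for $\Psi|_Z$ gives $\vol_N(Z)\leq C\,V(g)$, with $C$ independent of $g$.
\end{proof}

\section{Smith inequality for long bars}\label{se:smith}

In this section, $p$ is an odd prime, the ground field is $\F_p$, and $G$ is a Hamiltonian such that $G^{(p)}$ is non-degenerate. We write $\psi:=\varphi_G$ and $\Delta:=\Delta(G^{(p)})$. The letters $x$ and $y$ denote contractible orbits of $G^{(p)}$, and $d$ is its Floer differential.

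\subsection{The equivariant differential}

The $\Z/p\Z$-equivariant Floer complex of $G^{(p)}$ is free over $\Lambda_0[[u]]$, with generators $x$ and $\theta x$. The variables $u$ and $\theta$ have homological degrees $-2$ and $-1$. We need the following properties of its differential $D$.

\begin{thm}[Shelukhin \cite{She22}, after \cite{Sei15,SZh21}]\label{thm:tate}\leavevmode
\begin{enumerate}[(i)]
\item Let $\kappa,\kappa'\in\{0,1\}$, $i\geq0$ and $j:=2i+\kappa'-\kappa$. The coefficient of $u^i\theta^{\kappa'}y$ in $D(\theta^\kappa x)$ belongs to $\F_p\cdot T^{a(x)-a(y)+1-j}$. It vanishes unless $j\geq0$ and $a(x)-a(y)+1-j\geq0$.
\item The terms with $j=0$ form two diagonal blocks, each of which is a Floer differential of $G^{(p)}$ up to sign.
\item Over the Novikov field with ground field $\F_p((u))$, the rank of $D$ is twice the rank of $d$. The non-zero exponents of $D$ are the non-zero numbers $p\beta_i(\psi;\F_p)$, each taken twice.
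\end{enumerate}
\end{thm}

Items (i) and (ii) are part of the construction. The coefficient in (i) counts solutions of a parametrized Floer equation along which the index drops by $1-j$, and the power of $T$ is their energy. Item (iii) is the main step in Shelukhin's proof of his inequality for the total bar length. It comes from the equivariant pair-of-pants product, which is a quasi-isomorphism over the valuation ring from the Tate complex of the $p$-th tensor power of the Floer complex of $G$.

By (i), the entries of $D$ are polynomials in $u$. Put $u=h^2$ and give $\Lambda(h)$ the Gauss valuation, defined by $\nu(\sum_jc_jh^j):=\min_j\nu(c_j)$. On $\Lambda[u]$ it agrees with the valuation used in (iii). Since $\nu(h)=0$, replacing each generator $\theta x$ by $h^{-1}\theta x$ does not change the exponents. In the new basis, the differential is a matrix
\begin{equation}\label{eq:Dh}
D(h)=D_0+hD_1+h^2D_2+\cdots
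\end{equation}
over $\Lambda_0[h]$. The entry of $D_j$ from either generator attached to $x$ to either generator attached to $y$ lies in $\F_p\cdot T^{a(x)-a(y)+1-j}$. The exponents of $D_0$ are the non-zero $\beta_i(\psi^p;\F_p)$, each taken twice.

\subsection{Rescaling the equivariant parameter}

Fix $\sigma\in(0,1)$. The substitution $h\mapsto T^\sigma h$ is an automorphism of the field $\Lambda(h)$, so the matrices $D(T^\sigma h)$, $D(h)$ and $D_0$ have the same rank. We estimate the exponents of $D(T^\sigma h)$ from below and from above.

\begin{lem}\label{lem:lower}
For all $i$, we have $e_i(D(T^\sigma h))\geq(1-\sigma)\,e_i(D(h))+\sigma-\sigma\Delta$.
\end{lem}

\begin{proof}
Let $\rho$ be the automorphism of $\Lambda(h)$ that fixes $h$ and sends $T^t$ to $T^{(1-\sigma)t}$. It multiplies valuations, hence exponents, by $1-\sigma$. Consider the term of degree $j$ in $h$ in an entry from $x$ to $y$. In $\rho(D(h))$ and in $D(T^\sigma h)$, its powers of $T$ are respectively
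\[
(1-\sigma)\big(a(x)-a(y)+1-j\big)
\quad\text{and}\quad
a(x)-a(y)+1-(1-\sigma)j .
\]
Their difference $\sigma(a(x)-a(y)+1)$ does not depend on $j$. Consequently,
\[
D(T^\sigma h)=T^\sigma\,Q^{-1}\rho(D(h))\,Q,
\]
where $Q$ multiplies both generators attached to $x$ by $T^{\sigma a(x)}$. It remains to apply Lemma~\ref{lem:conj} with $\eta=\sigma\Delta$.
\end{proof}

\begin{lem}\label{lem:upper}
The sum of the exponents of $D(T^\sigma h)$ that are at least $\sigma$ is at most the sum of the exponents of $D_0$ that are at least $\sigma$.
\end{lem}

\begin{proof}
Let $\mathcal R$ be the ring of series $\sum_{j\geq0}c_jh^j$ with $c_j\in\Lambda_0$ and $\nu(c_j)\to+\infty$. The Gauss valuation extends to its fraction field. After invertible row and column operations over $\Lambda_0$, we may assume that $D_0=\diag(A,B,0)$. Here $A$ is diagonal with entries $T^e$, $e<\sigma$, and $B$ is diagonal with entries $T^e$, $e\geq\sigma$. By \eqref{eq:Dh},
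\[
D(T^\sigma h)=
\begin{pmatrix}
A+T^\sigma hP_{11}&T^\sigma hP_{12}\\
T^\sigma hP_{21}&\diag(B,0)+T^\sigma hP_{22}
\end{pmatrix},
\]
where the $P_{ij}$ have entries in $\Lambda_0[h]$.

The entries of $X:=T^\sigma A^{-1}hP_{11}$ have positive valuation, so $I+X$ is invertible over $\mathcal R$. The upper left block $A':=A(I+X)$ thus has the same exponents as $A$, and $T^\sigma(A')^{-1}$ has entries in $\mathcal R$. We can therefore clear the off-diagonal blocks by row and column operations over $\mathcal R$. The result is $\diag(A',W(h))$, where
\[
W(h)=\diag(B,0)+T^\sigma hP_{22}-T^{2\sigma}h^2P_{21}(A')^{-1}P_{12}.
\]
The matrix $W(h)$ has entries in $\mathcal R$, and $W(0)=\diag(B,0)$.

Since $D(T^\sigma h)$ and $D_0$ have the same rank, the rank of $W(h)$ is the size of $B$. The minor of $W(h)$ in the position of $B$ has constant term $\det B$, so its valuation is at most $\nu(\det B)$. Hence the exponents of $W(h)$, which are non-negative, have sum at most $\nu(\det B)$. Those of $A'$ are all less than $\sigma$, and the lemma follows.
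\end{proof}

\begin{prop}\label{prop:smith}
For every $\sigma\in(0,1)$,
\[
\sum_{\beta_i(\psi^p;\F_p)\geq\sigma}\beta_i(\psi^p;\F_p)
\ \geq\
\sum_i\max\big\{0,\ (1-\sigma)\,p\,\beta_i(\psi;\F_p)-\sigma\Delta\big\}.
\]
\end{prop}

\begin{proof}
By Theorem~\ref{thm:tate}(iii) and Lemma~\ref{lem:lower}, each positive term $t$ on the right-hand side gives two exponents of $D(T^\sigma h)$ that are at least $t+\sigma$. Different terms give different places in the ordered list of exponents. By Lemma~\ref{lem:upper}, the sum of all these exponents is at most twice the left-hand side.
\end{proof}

\section{Proof of the main theorems}\label{se:proof}

\subsection{Lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:bars}]
Write $\varphi=\varphi_H$ and $b:=\beta(\varphi;\Q)>0$. Take $R$ and $\mathcal U$ from Corollary~\ref{cor:Delta}, and set
\[
\sigma:=\min\Big\{\frac12,\frac{b}{8R}\Big\},\qquad\varepsilon:=\frac\sigma2 .
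\]
By Lemma~\ref{lem:fields}, $\beta(\varphi;\F_p)>b/2$ for every large odd prime $p$. Fix such a prime. Choose Hamiltonians $G\in\mathcal U$ tending to $H$ in the $C^2$-topology, with $G^{(p)}$ non-degenerate. When $G$ is close enough to $H$, \eqref{eq:stab} gives $\beta(\varphi_G;\F_p)\geq b/2$ and $b_\varepsilon(\varphi^p;\F_p)\geq b_\sigma(\varphi_G^p;\F_p)$. By Proposition~\ref{prop:smith},
\[
b_\varepsilon(\varphi^p;\F_p)\,\beta(\varphi_G^p;\F_p)
\geq(1-\sigma)\frac{pb}2-\sigma Rp\geq\frac{pb}8 .
\]
Letting $G$ tend to $H$ finishes the proof.
\end{proof}

\begin{cor}\label{cor:bounded}
Assume that $\beta(\varphi;\Q)>0$ and that $\beta(\varphi^p;\F_p)$ stays bounded as $p$ ranges over the large primes. Then there is $c>0$ such that $V(\varphi^p)\geq cp$ for every prime $p$.
\end{cor}

\begin{proof}
For large $p$, combine Theorem~\ref{thm:bars} with Proposition~\ref{prop:crofton}. Since $V>0$, we can decrease $c$ to cover the remaining primes.
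\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound on $V$ follows from Theorem~\ref{thm:depth} and Corollary~\ref{cor:bounded}. The bound on $\Gamma$ then follows from \eqref{eq:VGamma}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
If $\beta(\varphi^m;\Q)>0$, apply Theorem~\ref{thm:main} to $\varphi^m$. By Bertrand's postulate, for every large $k$ there is a prime $p$ with $k/4\leq mp\leq k$. This gives both bounds for large $k$, and hence for all $k$ after decreasing $c$. The last assertion is Proposition~\ref{prop:bar}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Write $\varphi=\varphi_H$ and consider the integrals of $S_1$ against the $\Phi$-invariant probability measures on $E$.

Suppose first that these integrals are not all equal. We apply Polterovich's action difference argument \cite{Pol02} on $E$. By ergodic decomposition and Birkhoff's theorem, there are $\ell,\ell'\in E$ such that $S_k(\ell)/k$ and $S_k(\ell')/k$ converge to different limits. As $E$ is connected, they are joined by a smooth arc $\gamma$. By \eqref{eq:cocycle},
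\[
|S_k(\ell)-S_k(\ell')|\leq\|\alpha\|_\infty\big(\mathrm{length}(\gamma)+\mathrm{length}(\Phi^k\circ\gamma)\big).
\]
This gives (ii) for large $k$, and hence for all $k$ after decreasing $c$.

Suppose now that all the integrals are equal to $\tau$. Then $S_k/k$ converges uniformly to $\tau$. Let $\ell\in E$ lie over a fixed point of $\varphi^k$. The points $\Phi^{ki}(\ell)$ lie in a single fiber, so \eqref{eq:cocycle} and Lemma~\ref{lem:S}(i) give $|S_{km}(\ell)-mS_k(\ell)|\leq mC_0$ for all $m\geq1$. Dividing by $m$ and letting $m$ tend to infinity, we get
\[
|S_k(\ell)-k\tau|\leq C_0 .
\]
Let $G$ be non-degenerate and sufficiently $C^2$-close to $H^{(k)}$. The fixed points of $\varphi_G$ are close to $\fix(\varphi^k)$, and $S_1^G$ is uniformly close to $S_k^H$. By Lemma~\ref{lem:S}(ii), every contractible orbit $x$ of $G$ therefore satisfies $|a(x)-k\tau|\leq2C_0+1$. Using \eqref{eq:betaDelta} and letting $G$ tend to $H^{(k)}$, we obtain
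\[
\beta(\varphi^k;\F)\leq4C_0+3
\]
for every $k$ and every field $\F$. Corollary~\ref{cor:bounded} now gives (i).
\end{proof}

\subsection{Sharpness}\label{se:sharp}

Choose more than $\dim H_*(M;\Q)$ disjoint Darboux balls in $M$. Let $H$ vanish outside them and be a compactly supported function of $|z|^2$ in each of them. In each ball,
\[
\varphi_H^k(z)=e^{ikf(|z|^2)}z
\]
for a smooth function $f$, and we may arrange that $f(0)\notin2\pi\Z$. The centers are then non-degenerate contractible fixed points, so $\beta(\varphi_H;\Q)>0$ by Proposition~\ref{prop:bar}. In these charts, $\ud\varphi_H^k$ is the sum of a unitary matrix and a matrix of rank at most one and norm $O(k)$. All its minors are thus $O(k)$, and $V(\varphi_H^k)=O(k)$. The linear rate in Theorem~\ref{thm:main} and Corollary~\ref{cor:gap} cannot be improved.

\end{document}
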